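# Sum rules for canonical systems and Airy operators with discrete spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterise two classes of operators with discrete spectrum by their spectral measures, in each case through an identity whose terms are all non-negative. The first class consists of canonical systems $y'=zJHy$ on $[0,1)$ with $\det H=1$ for which $H$, viewed as a curve in the hyperbolic plane, has finite weighted Dirichlet energy. The second consists of the operators $-d^2/dx^2+x+V$ on the half-line with $V\in L^2$. One quarter of the energy of $H$, respectively of $\|V\|^2$, equals an entropy of the norming constants plus a Coulomb energy of the eigenvalues. All data for which these two quantities are finite occur exactly once, subject to one normalisation at infinity in the second case.

These results are counterparts, for purely discrete spectrum, of the theorems of Szegő and of Killip and Simon. We deduce a description of all possible spectra, a nonlinear Plancherel identity for Dirac operators on an interval, and uniqueness in extremal problems for eigenvalues.

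**Table of contents**

1. Introduction
2. Finite sum rules
3. Proof of the sum rule for canonical systems
4. Proof of the sum rule for Airy operators
5. Further discussion of the main theorems
6. Relation to previous work

Appendix A. Sequences of finite energy

## 1. Introduction

Consider the canonical system
$$
y'(t)=zJH(t)y(t),\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\tag{1.1}
$$
with a real, positive semi-definite, locally integrable Hamiltonian $H$. Let $W(t,z)$ solve $\partial_tW\,J=zWH$ with $W(0,z)=I$, and write $g\star\zeta$ for the Möbius action of a matrix $g$. If $\int\operatorname{tr}H=\infty$, then $W(t,z)\star\zeta$ converges at the right endpoint to the Weyl coefficient $q_H(z)$. The measure in its Herglotz representation is the spectral measure. By de Branges' theorem [3, 20], $q_H$ determines $H$ up to reparameterisation.

A basic problem is to make this correspondence explicit. Langer, Pruckner and Woracek [14] determined $|q_H(ir)|$ up to universal factors from the primitive of $H$, and Reiffenstein [19] did the same for $\operatorname{Im}q_H(ir)$. Discreteness of the spectrum and growth of the eigenvalues are treated in [21, 15]. Such results concern the distribution of the spectral measure on large intervals.

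The most precise information comes from *sum rules*. These equate a non-negative functional of the coefficients with a non-negative functional of the measure, and they characterise a class of operators completely. The classical ones [22, 12, 13] contain a logarithmic integral of the spectral density, so they say nothing when the spectrum is discrete. We prove two sum rules for that case.

Both have the same spectral side. Put $F(s):=s-1-\log s\ge0$, and fix a strictly increasing reference sequence $(a_n)$. For a strictly increasing sequence $\lambda=(\lambda_n)$ and positive numbers $w=(w_n)$ set
$$
E(\lambda):=\sum_{i\ne j}F\Big(\frac{\lambda_i-\lambda_j}{a_i-a_j}\Big),\qquad
S(\lambda,w):=\sum_nF(w_n)+E(\lambda).\tag{1.2}
$$

For the first result, identify a matrix $H=\left(\begin{smallmatrix}h_1&h_3\\h_3&h_2\end{smallmatrix}\right)>0$ of determinant one with the point $\zeta=(h_3+i)/h_2$ of the upper half-plane. For $g\in SL_2(\mathbb R)$ the matrix $gHg^T$ corresponds to $g\star\zeta$. Moreover, $\operatorname{tr}H=2\cosh d(i,\zeta)$, where $d$ is the hyperbolic distance.

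Let $\mathcal H$ be the set of pairs $(H,\omega)$ with $\omega\in\mathbb R\cup\{\infty\}$, where $H$ is locally absolutely continuous on $[0,1)$, $\det H=1$, $H(0)=I$, and
$$
\mathcal E(H):=\int_0^1(1-t)\,|\dot H(t)|^2\,dt<\infty,\qquad |\dot H|:=\frac{|\zeta'|}{\operatorname{Im}\zeta}.
$$
The Cauchy–Schwarz inequality gives $d(i,\zeta(t))^2\le\mathcal E(H)\log\frac1{1-t}$, so $H$ is integrable. The function $q(z):=W(1,z)\star\omega$ is the Weyl coefficient of $H$ prolonged by a constant Hamiltonian of rank one. Its spectral measure has the form $\mu=\sum_{n\in\mathbb Z}w_n\delta_{\lambda_n}$.

**1.1 Theorem.** *Let $a_n=\pi n$, $n\in\mathbb Z$. The map $(H,\omega)\mapsto\mu$ is a bijection from $\mathcal H$ onto the set of measures $\sum_{n\in\mathbb Z}w_n\delta_{\lambda_n}$ with $S(\lambda,w)<\infty$. It satisfies*
$$
\frac14\int_0^1(1-t)\,|\dot H(t)|^2\,dt=\sum_nF(w_n)+\sum_{i\ne j}F\Big(\frac{\lambda_i-\lambda_j}{\pi(i-j)}\Big).\tag{1.3}
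$$

For the second result, let $V\in L^2(0,\infty)$ be real, and let
$$
A_V=-\frac{d^2}{dx^2}+x+V(x)
$$
carry the Dirichlet condition at $0$. It has simple eigenvalues $\lambda_1<\lambda_2<\dots$ with normalised eigenfunctions $\varphi_n$. Its spectral measure is $\sum w_n\delta_{\lambda_n}$ with $w_n=\varphi_n'(0)^2$. For $V=0$, the numbers $-\lambda_n$ are the zeros of the Airy function, and $w_n=1$.

**1.2 Theorem.** *Let $(a_n)_{n\ge1}$ be the eigenvalues of $A_0$. The map $V\mapsto(\lambda,w)$ is a bijection from the real space $L^2(0,\infty)$ onto the set of data with $S(\lambda,w)<\infty$ and $\lambda_n-a_n\to0$. It satisfies*
$$
\frac14\int_0^\infty V(x)^2\,dx=\sum_nF(w_n)+\sum_{i\ne j}F\Big(\frac{\lambda_i-\lambda_j}{a_i-a_j}\Big).\tag{1.4}
$$

**1.3 Remark.**

(i) Put $\xi_n=\lambda_n-a_n$. By Lemma A.1, $S(\lambda,w)$ is finite exactly when
$$
\sum_n(w_n-1)^2<\infty\qquad\text{and}\qquad\sum_{i\ne j}\Big(\frac{\xi_i-\xi_j}{a_i-a_j}\Big)^2<\infty .
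$$
So the nonlinear spectral map has a convex range, described by linear function spaces and positivity.

(ii) No regularity has to be assumed in the converse direction. Suppose an arbitrary Hamiltonian has a spectral measure as in Theorem 1.1. Then its Weyl coefficient differs from that of a pair in $\mathcal H$ only by a real linear function. Likewise, a locally integrable potential in the limit point case with data as in Theorem 1.2 must equal $x+V$ with $V\in L^2$.

(iii) The eigenvalues in Theorem 1.1 need not stay at bounded distance from a lattice. For instance, $\lambda_n=\pi n+\log\log(|n|+10)$ is admissible. In Theorem 1.2 the condition $\lambda_n-a_n\to0$ only excludes a constant added to the potential, and in fact $\lambda_n=a_n+O(n^{-1/3}\log n)$. See Lemma A.3.

Eigenvalues and norming constants enter (1.2) separately. This gives the following description of spectra and isospectral sets.

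**1.4 Corollary.** *A strictly increasing sequence $(\lambda_n)_{n\ge1}$ is the spectrum of some $A_V$ with $V\in L^2$ if and only if $E(\lambda)<\infty$ and $\lambda_n-a_n\to0$. The potentials with this spectrum are parameterised by the positive sequences $w\in1+\ell^2$. Exactly one of them has least norm, namely the one with $w\equiv1$, and its squared norm is $4E(\lambda)$.*

*The same holds for $\mathcal H$, with $\mathcal E(H)$ in place of $\|V\|^2$ and without the condition at infinity.*

**Notation.** We write $s_{ij}=(\lambda_i-\lambda_j)/(a_i-a_j)$ and $\xi=\lambda-a$. Data converge *termwise* if each $\lambda_n$ and each $w_n$ converges. The letter $C$ denotes constants that do not depend on the discretisation parameter $N$.

### About the method of proof

Both theorems are limits of finite identities. Those come from the determinant formulae behind the matrix models of Killip–Nenciu [11] and Dumitriu–Edelman [7]. We expand around the equilibrium configuration, which consists of roots of unity in one case and of Hermite zeros in the other. The linear terms cancel, and every remaining term is non-negative.

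We then use semicontinuity twice, as Killip and Simon did [12]:

- Discretising the coefficient and applying Fatou's lemma bounds $S$ by the coefficient side.
- Discretising the spectral data and applying weak compactness produces a coefficient with these data and the reverse bound.

Inverse uniqueness turns the two inequalities into an identity. No asymptotic expansion of eigenfunctions is needed. The scaling limits are deterministic versions of those in [18, 24].

### Further perspective

The two unperturbed operators have a common feature: all their norming constants are equal. The argument depends on this, and it gives no result for other confining potentials such as $x^2$. It would be interesting to know what replaces $E$ there.

Formula (1.4) also suggests that $E/2$ is the rate function of the $\mathrm{Airy}_\beta$ process as $\beta\to\infty$. We do not prove this.

The finite identities are derived in Section 2, and the limits are taken in Sections 3 and 4. Section 5 contains applications and an example. Section 6 compares the results with the literature. The appendix treats the approximation of sequences in the energy $E$.

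## 2. Finite sum rules

### 2.1 Step Hamiltonians

Let $N\ge2$. A *step pair* consists of $\omega\in\mathbb R\cup\{\infty\}$ and a Hamiltonian of determinant one that corresponds to a constant point $\zeta_k$ on $[\frac kN,\frac{k+1}N)$, $k=0,\dots,N-1$, with $\zeta_0=i$. Put $d_k=d(\zeta_k,\zeta_{k+1})$ and
$$
\mathcal E_N:=\sum_{k=0}^{N-2}(N-1-k)\log\cosh^2\frac{d_k}2 .
$$

We need the following facts about the Schur algorithm; see [22] and [11, §4]. Given $|\gamma_0|,\dots,|\gamma_{N-2}|<1=|\gamma_{N-1}|$, define functions of $\eta$ by
$$
f_{N-1}=\gamma_{N-1},\qquad f_k=\frac{\gamma_k+\eta f_{k+1}}{1+\overline{\gamma_k}\,\eta f_{k+1}} .\tag{2.1}
$$
Then
$$
\frac{1+\eta f_0}{1-\eta f_0}=\sum_{j=1}^Np_j\frac{e^{i\theta_j}+\eta}{e^{i\theta_j}-\eta}
$$
for a probability measure $\sum p_j\delta_{e^{i\theta_j}}$ with exactly $N$ atoms. Every such measure arises in this way, and
$$
\prod_jp_j\prod_{i<j}|e^{i\theta_i}-e^{i\theta_j}|^2=\prod_{k=0}^{N-2}(1-|\gamma_k|^2)^{N-1-k}.\tag{2.2}
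$$

**2.1 Lemma.** *The spectral data of step pairs are exactly the data with $\lambda_{n+N}=\lambda_n+\pi N$, $w_{n+N}=w_n$ and $w_1+\dots+w_N=N$. For any set $P$ of $N$ consecutive integers, and with $a_n=\pi n$,*
$$
\mathcal E_N=\sum_{i\in P}\Big[F(w_i)+\sum_{j\in\mathbb Z\setminus\{i\}}F(s_{ij})\Big].\tag{2.3}
$$

*Proof.* ① Let $\Phi(\zeta)=(\zeta-i)/(\zeta+i)$ and $\eta=e^{2iz/N}$. Choose $g_k\in SL_2(\mathbb R)$ with $g_0=I$ and $g_k\star i=\zeta_k$. The $k$-th step has transfer matrix $g_ke^{-zJ/N}g_k^{-1}$, and $\Phi(e^{-zJ/N}\star\zeta)=\eta\,\Phi(\zeta)$.

Let $q_k$ be the Weyl coefficient of the part starting at $k/N$, so that $q_N=\omega$. Put $f_k=\Phi(g_k^{-1}\star q_{k+1})$. Then $\Phi(g_k^{-1}\star q_k)=\eta f_k$. Hence $f_k$ is the image of $\eta f_{k+1}$ under the disc automorphism $\Phi g_k^{-1}g_{k+1}\Phi^{-1}$.

The value $\gamma_k$ of this automorphism at $0$ has modulus $\tanh(d_k/2)$. Multiplying $g_1,g_2,\dots$ successively by rotations on the right, we obtain (2.1). Conversely, any parameters $\gamma_k$ define matrices $g_k$ and a boundary value $\omega$. Therefore
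$$
q_0(z)=i\,\frac{1+\eta f_0}{1-\eta f_0}=\sum_jp_j\cot\Big(\frac{\theta_j}2-\frac zN\Big).
$$
This function has mass $Np_j$ at each point of $\frac N2\theta_j+\pi N\mathbb Z$, which proves the first assertion.

② For distinct $i,j\in P$ put $x=(\lambda_i-\lambda_j)/N$ and $x_0=\pi(i-j)/N$. The expansions of the cotangent and the sine give
$$
\sum_{m\in\mathbb Z}F(s_{i,j+mN})=\sum_{m\in\mathbb Z}F\Big(\frac{x-\pi m}{x_0-\pi m}\Big)=(x-x_0)\cot x_0-\log\frac{\sin x}{\sin x_0}.
$$
Also $s_{i,i+mN}=1$ for $m\neq0$. Now sum over $i\ne j$. The linear terms cancel, because $x-x_0=(\xi_i-\xi_j)/N$ and $\sum_{j\in P\setminus\{i\}}\cot\frac{\pi(i-j)}N=0$.

Finally, $\prod_{i\ne j}2|\sin x_0|=N^N$ and $\sum_PF(w_i)=-\sum_j\log(Np_j)$. So the right-hand side of (2.3) is minus the logarithm of (2.2), and this equals $\mathcal E_N$. ∎

### 2.2 Jacobi matrices

Let $\mathsf J$ be an $N\times N$ Jacobi matrix with diagonal entries $b_k$ and off-diagonal entries $\alpha_k>0$. Let $x_1>\dots>x_N$ be its eigenvalues, and let $p_j$ be the squared first components of its unit eigenvectors. All distinct $x_j$ and all positive $p_j$ with sum one occur.

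Let $h_1>\dots>h_N$ be the zeros of the Hermite polynomial $\mathrm{He}_N$. These are the eigenvalues of the matrix $\mathsf J^0$ with $b_k=0$ and $\alpha_k=\sqrt{N-k}$. Put $\varepsilon=N^{-1/3}$ and
$$
\lambda_j^N=N^{1/6}(2\sqrt N-x_j),\qquad a_j^N=N^{1/6}(2\sqrt N-h_j),\qquad w_j^N=Np_j,
$$
$$
\mathcal E(\mathsf J):=\frac12\sum_{k=1}^Nb_k^2+\sum_{k=1}^{N-1}(N-k)\,F\Big(\frac{\alpha_k^2}{N-k}\Big).
$$

**2.2 Lemma.** *We have*
$$
\mathcal E(\mathsf J)=\sum_jF(w_j^N)+\sum_{i\ne j}F\Big(\frac{\lambda_i^N-\lambda_j^N}{a_i^N-a_j^N}\Big)+\frac\varepsilon2\sum_j(\lambda_j^N-a_j^N)^2.\tag{2.4}
$$

*Proof.* Compute the Gram determinant of $e_1,\mathsf Je_1,\dots,\mathsf J^{N-1}e_1$ in the standard basis and in the eigenbasis. This gives
$$
\prod_jp_j\prod_{i<j}(x_i-x_j)^2=\prod_k\alpha_k^{2(N-k)}.
$$
For $\mathsf J^0$ all weights equal $1/N$, since $\langle(z-\mathsf J^0)^{-1}e_1,e_1\rangle=\mathrm{He}_{N-1}/\mathrm{He}_N=\mathrm{He}_N'/(N\,\mathrm{He}_N)$.

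Hermite's differential equation gives Stieltjes' relation $\sum_{j\ne i}(h_i-h_j)^{-1}=h_i/2$. With $r_j=x_j-h_j$, it follows that $\sum_{i\ne j}(r_i-r_j)/(h_i-h_j)=\sum_jr_jh_j$. The right-hand side of (2.4) therefore equals
$$
\sum_j\Big(r_jh_j+\frac{r_j^2}2\Big)-\sum_k(N-k)\log\frac{\alpha_k^2}{N-k}.
$$
The first sum is $\frac12\big(\operatorname{tr}\mathsf J^2-\operatorname{tr}(\mathsf J^0)^2\big)=\frac12\sum b_k^2+\sum\big(\alpha_k^2-(N-k)\big)$. ∎

## 3. Proof of the sum rule for canonical systems

In this section $a_n=\pi n$. Let $H$ be integrable on $(0,1)$ with $\det H=1$. The numerator and denominator of $W(1,z)\star\omega$ are entire and have no common zeros. The zeros of the denominator are real and simple. They are unbounded in both directions, because for real $z$ the Prüfer angle moves monotonically with speed at least $|z|/\operatorname{tr}H$.

If $H^N\to H$ in $L^1(0,1)$ and $\omega^N\to\omega$, then the transfer matrices converge locally uniformly in $z$. By Hurwitz's theorem, the spectral data then converge termwise after a shift of the index.

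### 3.1 Compactness

**3.1 Lemma.** *Let $(H^N,\omega^N)$ be step pairs along a sequence $N\to\infty$, with $\mathcal E_N$ bounded. Then a subsequence converges to some $(H,\omega)\in\mathcal H$, with $H^N\to H$ in $L^1(0,1)$. If $(\lambda,w)$ are the data of the limit, then along this subsequence*
$$
\tfrac14\mathcal E(H)\le\liminf\mathcal E_N,\qquad S(\lambda,w)\le\liminf\mathcal E_N .
$$

*Proof.* We have $\log\cosh^2(d_k/2)\le C/(N-1-k)$. So the $d_k$ are uniformly bounded, and therefore $\sum(N-1-k)d_k^2\le C$. The Cauchy–Schwarz inequality gives
$$
d(i,\zeta_m)^2\le C\sum_{k<m}\frac1{N-1-k}\le C\Big(1+\log\frac1{1-t}\Big),\qquad t\in\Big[\frac mN,\frac{m+1}N\Big).
$$
Hence the functions $\operatorname{tr}H^N$ have a common integrable majorant.

Join the points $\zeta_k$, placed at the times $k/N$, by geodesics of constant speed $Nd_k$, and call the resulting curve $\hat\zeta^N$. Fix $T<1$. For $k\le TN$ the $d_k$ tend to zero uniformly, so $\log\cosh^2(d_k/2)=(1+o(1))\,d_k^2/4$. Thus
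$$
\mathcal E_N\ge\frac{1-o(1)}4\int_0^T(1-t)\,\frac{|(\hat\zeta^N)'|^2}{(\operatorname{Im}\hat\zeta^N)^2}\,dt .
$$
On $[0,T]$ the curves stay in a compact part of the half-plane and are bounded in $H^1$. A subsequence converges uniformly, and weakly in $H^1$, on every such interval. We may also assume that $\omega^N$ converges.

Weak lower semicontinuity, followed by $T\to1$, gives the first inequality. Dominated convergence gives $H^N\to H$ in $L^1$. For the second inequality, shift the index so that the data converge termwise, centre $P$ at $0$ in (2.3), and apply Fatou's lemma. ∎

### 3.2 Periodic approximation of spectral data

**3.2 Lemma.** *If $S(\lambda,w)<\infty$, then along some sequence $N\to\infty$ there are step pairs whose data converge termwise to $(\lambda,w)$ and which satisfy $\limsup\mathcal E_N\le S(\lambda,w)$.*

*Proof.* Apply Lemma A.2, and replace $w_n$ by $1$ for large $|n|$. By a diagonal argument it suffices to treat the case where $\xi_n=0$ and $w_n=1$ outside a finite interval $B\subset\mathbb Z$.

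For large $N$, let $P\supset B$ be a period centred at $0$, and put $Z=N^{-1}\sum_Pw_n$. Then $Z\to1$. Extend $\xi|_P$ and $Z^{-1}w|_P$ periodically. The resulting data converge termwise, and by Lemma 2.1 they belong to a step pair.

We estimate the right-hand side of (2.3). First,
$$
\sum_PF(w_n/Z)=N\log Z-\sum_P\log w_n\le\sum_nF(w_n).
$$
The double sum runs over pairs $(i,j)$ modulo simultaneous translation by $N$. There are three kinds of pairs.

- If neither index lies in $B+N\mathbb Z$, the term vanishes.
- If the indices lie in two different translates of $B$, the total contribution is $O(N^{-2})$.
- Each remaining pair has a representative with one index in $B$. These representatives give distinct terms of $E(\lambda)$.

Hence $\mathcal E_N\le S(\lambda,w)+O(N^{-2})$. ∎

### 3.3 Conclusion

*Proof of Theorem 1.1.* ① Let $(H,\omega)\in\mathcal H$, and consider the step pairs with $\zeta_k=\zeta(k/N)$ and the same $\omega$. We have
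$$
\log\cosh^2\frac{d_k}2\le\frac{d_k^2}4\le\frac1{4N}\int_{k/N}^{(k+1)/N}|\dot H|^2\,dt,
$$
and $(N-1-k)/N\le1-t$ on the interval of integration. So $\mathcal E_N\le\frac14\mathcal E(H)$. The limit in Lemma 3.1 is necessarily $(H,\omega)$, and therefore $S(\lambda,w)\le\frac14\mathcal E(H)$.

② Let data with $S(\lambda,w)<\infty$ be given. Then $\lambda_n\to\pm\infty$ as $n\to\pm\infty$, by Lemma A.1. Apply Lemma 3.1 to the step pairs from Lemma 3.2. Their spectral measures converge vaguely both to $\sum w_n\delta_{\lambda_n}$ and to the spectral measure of the limit. So there is a pair in $\mathcal H$ with the given measure and with $\frac14\mathcal E(H)\le S(\lambda,w)$.

③ Suppose two pairs in $\mathcal H$ have the same spectral measure. Their Weyl coefficients differ by a real linear function. The function $q(rz)$ is the Weyl coefficient of $H(\cdot/r)$, which tends to $I$ in $L^1_{\rm loc}$ as $r\to\infty$. Hence $q(ir)\to i$ for both pairs; see also [8, Theorem 3.1]. So the Weyl coefficients coincide.

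By de Branges' uniqueness theorem, the prolonged Hamiltonians agree up to reparameterisation. The condition $\det H=1$ fixes the parameter on $[0,1)$, and then $\omega=W(1,z)^{-1}\star q(z)$ is determined as well.

Thus the map is bijective, and ① and ② give (1.3). ∎

## 4. Proof of the sum rule for Airy operators

Let $\mathcal D=\{f\in H^1_0(0,\infty):\sqrt x f\in L^2\}$. This space embeds compactly in $L^2$, and $C_c^\infty(0,\infty)$ is dense in it. The operator $A_V$ is associated with the form
$$
\mathfrak a_V(f,g)=\int_0^\infty\big(f'g'+(x+V)fg\big)\,dx
$$
on $\mathcal D$. Since $\|f\|_\infty^2\le2\|f\|\|f'\|$, the term containing $V$ is infinitesimally form bounded. In particular $A_V$ is bounded below, and it is in the limit point case at infinity.

For a Jacobi matrix as in §2.2 write $\alpha_k=\sqrt{N-k}+c_k$ and $c_N=0$. Define step functions $u_N,v_N$ which take the values
$$
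u_k=-N^{1/6}b_k,\qquad v_k=-2N^{1/6}c_k
$$
on $((k-1)\varepsilon,k\varepsilon]$, $1\le k\le N$, and vanish elsewhere. Then $\|u_N\|^2=\sum b_k^2$ and $\|v_N\|^2=4\sum c_k^2$.

### 4.1 The limit at the spectral edge

**4.1 Lemma.** *Suppose that $u_N\rightharpoonup u$ and $v_N\rightharpoonup v$ weakly in $L^2$, along a sequence $N\to\infty$. Then $(\lambda^N,w^N)$ converges termwise to the data of $A_V$, where $V=u+v$. Moreover, $a_n^N\to a_n$ for every $n$, and $a_n^N\ge a_n/15$ for all $n\le N$.*

*Proof.* ① *The discrete form.* Give $\mathbb R^N$ the inner product $\langle f,g\rangle=\varepsilon\sum f_kg_k$. Put $f_0=f_{N+1}=0$ and
$$
\nabla f_k=\frac{f_{k+1}-f_k}{\varepsilon},\qquad \sigma_k=\sqrt{1-\frac kN},\qquad U_k=\frac{2-\sigma_k-\sigma_{k-1}}{\varepsilon^2}.
$$
Then $U_k\ge k\varepsilon/2$, and $U_k-k\varepsilon\to0$ uniformly when $k\varepsilon$ stays bounded. The matrix $L=N^{1/6}(2\sqrt N-\mathsf J)$ satisfies
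$$
\langle Lf,g\rangle=\varepsilon\sum_{k=0}^N\sigma_k\nabla f_k\nabla g_k+\varepsilon\sum_{k=1}^N(U_k+u_k)f_kg_k+\frac\varepsilon2\sum_{k=1}^{N-1}v_k(f_kg_{k+1}+f_{k+1}g_k).\tag{4.1}
$$
Let $Q(f)$ denote this expression for $g=f$ and $u_k=v_k=0$. Let $\hat f$ be the piecewise linear function with $\hat f(k\varepsilon)=f_k$, extended by zero.

We have $\sum(1-\sigma_k)(\nabla f_k)^2\le2\sum U_kf_k^2$, so $\|\hat f'\|^2\le2Q(f)$. Also $\int x\hat f^2\le3Q(f)$ and $\|\hat f\|^2\ge\frac13\langle f,f\rangle$. Therefore
$$
\mathfrak a_0(\hat f,\hat f)\le5Q(f),\tag{4.2}
$$
and the min–max principle gives $a_n\le15a_n^N$.

Next, $\max f_k^2\le2\langle f,f\rangle^{1/2}\|\hat f'\|$. So the terms of $\langle Lf,f\rangle$ containing $u_k$ and $v_k$ are bounded by $C\langle f,f\rangle^{3/4}Q(f)^{1/4}$. It follows that
$$
\langle Lf,f\rangle\ge\tfrac12Q(f)-C\langle f,f\rangle.\tag{4.3}
$$

② *Passage to the limit.* Let $Q(f^N)$ be bounded. By (4.2), a subsequence of $\hat f^N$ converges to some $g\in\mathcal D$, weakly in $\mathcal D$, strongly in $L^2$, and uniformly. The step functions with values $f_k^N$ differ from $\hat f^N$ by $O(\varepsilon)$ in $L^2$. Hence discrete inner products of such sequences converge to the continuous ones.

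Let $\psi\in C_c^\infty[0,\infty)$ and $\psi^N=(\psi(k\varepsilon))_{k=1}^N$. In (4.1) the value $\psi(0)$ is replaced by zero, which adds $\psi(0)f_1^N/\varepsilon$ to the first sum. In every other term a weakly convergent factor is paired with a strongly convergent one. Thus
$$
\langle Lf^N,\psi^N\rangle-\psi(0)\frac{f_1^N}\varepsilon\longrightarrow\int_0^\infty\big(g'\psi'+(x+V)g\psi\big)\,dx.\tag{4.4}
$$

③ *Eigenvalues.* Apply (4.4) to samples of functions from an $n$-dimensional subspace of $C_c^\infty(0,\infty)$. The min–max principle gives $\limsup\lambda_n^N\le\lambda_n$. By (4.3), the first $n$ eigenvalues of $L$ are bounded, and its first $n$ normalised eigenvectors have bounded $Q$.

Along a subsequence, these eigenvalues converge to numbers $\ell_1\le\dots\le\ell_n$ with $\ell_j\le\lambda_j$. The eigenvectors converge to orthonormal functions $g_1,\dots,g_n$. By (4.4) with $\psi(0)=0$, we have $A_Vg_j=\ell_jg_j$. Since the spectrum is simple, this forces $\ell_j=\lambda_j$ and $g_j=\pm\varphi_j$. The limits do not depend on the subsequence, so $\lambda_n^N\to\lambda_n$. The case $\mathsf J=\mathsf J^0$ gives $a_n^N\to a_n$.

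④ *Norming constants.* Let $f^N$ be the $n$-th normalised eigenvector, with signs chosen so that its limit is $\varphi_n$. Take $\psi(0)=1$ in (4.4) and integrate by parts:
$$
\frac{f_1^N}\varepsilon\longrightarrow\lambda_n\int\varphi_n\psi-\int\big(\varphi_n'\psi'+(x+V)\varphi_n\psi\big)=\varphi_n'(0).
$$
Finally, $w_n^N=N\varepsilon(f_1^N)^2=(f_1^N/\varepsilon)^2$. ∎

The same steps, applied directly to the forms $\mathfrak a_{V_k}$, show that weak convergence $V_k\rightharpoonup V$ implies termwise convergence of the spectral data. We use this in Section 5.

### 4.2 The two sides of the finite identity

**4.2 Lemma.**

(i) *If $\mathcal E(\mathsf J_N)$ is bounded, then $u_N$ and $v_N$ are bounded in $L^2$. If they converge weakly to $u$ and $v$, then $\frac14\|u+v\|^2\le\liminf\mathcal E(\mathsf J_N)$.*

(ii) *For every $V\in L^2$ there are matrices $\mathsf J_N$ with $u_N,v_N\to V/2$ in $L^2$ and $\mathcal E(\mathsf J_N)\to\frac14\|V\|^2$.*

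*Proof.* Since $F(s^2)=(s-1)^2+2F(s)$, we have
$$
(N-k)F\Big(\frac{\alpha_k^2}{N-k}\Big)=c_k^2+2(N-k)F\Big(1+\frac{c_k}{\sqrt{N-k}}\Big).
$$
This is at least $c_k^2$, which proves the boundedness in (i). For bounded $c_k$ and $k\le N/2$ it equals $2c_k^2(1+O(N^{-1/2}))$. Keeping only these $k$, and noting that $N\varepsilon\to\infty$, we obtain
$$
\liminf\mathcal E(\mathsf J_N)\ge\tfrac12\|u\|^2+\tfrac12\|v\|^2\ge\tfrac14\|u+v\|^2 .
$$

For (ii), let $u_k=v_k$ be the mean of $V/2$ over the $k$-th cell if $k\le N/2$, and zero otherwise. The $c_k$ are bounded, so $\alpha_k>0$ for large $N$. The same expansion gives $\mathcal E(\mathsf J_N)=\frac12\|u_N\|^2+\frac12\|v_N\|^2+o(1)$. ∎

**4.3 Lemma.** *Let $S(\lambda,w)<\infty$ and $\lambda_n-a_n\to0$. Along some sequence $N\to\infty$ there are matrices $\mathsf J_N$ whose data converge termwise to $(\lambda,w)$ and which satisfy $\limsup\mathcal E(\mathsf J_N)\le S(\lambda,w)$.*

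*Proof.* Replace $\xi_n$ by $\operatorname{sgn}(\xi_n)(|\xi_n|-\tau)_+$, where $\tau>0$. The new sequence has finite support and tends termwise to $\xi$ as $\tau\to0$. By Lemma A.1(ii), the energy does not increase. Also replace $w_n$ by $1$ for large $n$. By a diagonal argument, we may assume that $\xi_n=0$ and $w_n=1$ for $n>m$.

Prescribe
$$
\lambda_j^N=a_j^N+\xi_j,\qquad w_j^N=\frac{w_j}Z,\qquad Z=\frac1N\sum_{j\le N}w_j .
$$
For large $N$ the $\lambda_j^N$ are strictly increasing, so these are the data of a Jacobi matrix. They converge termwise to $(\lambda,w)$.

Consider the three sums in (2.4). The first is at most $\sum F(w_n)$, as in Lemma 3.2. The third tends to zero. In the second, only pairs with an index $i\le m$ contribute, and each term converges. For large $j$ the term is $O(a_j^{-2})=O(j^{-4/3})$ uniformly in $N$, because $a_j^N\ge a_j/15$. By dominated convergence this sum tends to $E(\lambda)$. ∎

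### 4.3 Conclusion

We use Marchenko's uniqueness theorem [16]. It states that two real potentials in $L^1_{\rm loc}[0,\infty)$, in the limit point case at infinity and with the same Dirichlet spectral measure, agree almost everywhere.

*Proof of Theorem 1.2.* ① Let $V\in L^2$ have the data $(\lambda,w)$, and take the matrices from Lemma 4.2(ii). By Lemma 4.1, identity (2.4) and Fatou's lemma,
$$
S(\lambda,w)\le\tfrac14\|V\|^2 .
$$

② Let data with $S(\lambda,w)<\infty$ and $\lambda_n-a_n\to0$ be given, and take the matrices from Lemma 4.3. By Lemma 4.2(i), a subsequence of $(u_N,v_N)$ converges weakly to some $(u,v)$. Put $\tilde V=u+v$. Then $\frac14\|\tilde V\|^2\le S(\lambda,w)$, and by Lemma 4.1 the operator $A_{\tilde V}$ has the given data.

③ Return to the situation of ①. By Lemma A.3, $\lambda_n-a_n$ has a finite limit $c$. Apply ② to $(\lambda-c,w)$, which has the same value of $S$. The potentials $x+V$ and $x+\tilde V+c$ have the same spectral measure, so $V=\tilde V+c$.

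Both $V$ and $\tilde V$ lie in $L^2$. Hence $c=0$ and $V=\tilde V$, and the two inequalities give (1.4). Surjectivity is ②, and injectivity is Marchenko's theorem. ∎

## 5. Further discussion of the main theorems

### 5.1 Two regular endpoints

The weight $1-t$ disappears when both endpoints are treated alike.

**5.1 Corollary.** *Let $(H,\omega)\in\mathcal H$ satisfy $\int_0^1|\dot H|^2<\infty$. Normalise the real eigenfunctions by $\int_0^1y_n^THy_n=1$, and put $\rho_n(t)=y_n(t)^TH(t)y_n(t)$. Then*
$$
\frac14\int_0^1|\dot H|^2\,dt=\sum_nF(\rho_n(0))+\sum_nF(\rho_n(1))+2E(\lambda).\tag{5.1}
$$

*Proof.* Since $H(0)=I$, we have $w_n=\rho_n(0)$. Put $R=\operatorname{diag}(1,-1)$. For $g\in SL_2(\mathbb R)$, the function $g^{-T}R\,y(1-t)$ solves (1.1) with the Hamiltonian $\tilde H(t)=gRH(1-t)Rg^T$.

Choose $g$ so that $\tilde H(0)=I$ and the boundary condition at $0$ becomes the vanishing of the first component. This gives a pair in $\mathcal H$ with the same eigenvalues, with norming constants $\rho_n(1)$, and with energy $\int_0^1t|\dot H|^2dt$. Add the two instances of (1.3). ∎

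To pass to Dirac form, write $H=gg^T$ with $g(t)\in SL_2(\mathbb R)$ and $\Omega=g^{-1}g'$ symmetric. Then $\psi=g^Ty$ solves $\psi'=zJ\psi+\Omega\psi$. Moreover, $\rho_n=|\psi_n|^2$ and $|\dot H|=2\|\Omega\|$. So (5.1) expresses $\int_0^1\|\Omega\|^2$ through the eigenvalues and the boundary values of the eigenfunctions.

### 5.2 Stability

In this subsection and the next, $(a_n)$ is the spectrum of $A_0$.

**5.2 Proposition.** *Let $V_k,V\in L^2$ have the data $(\lambda^k,w^k)$ and $(\lambda,w)$. Then $V_k\to V$ in $L^2$ if and only if*
$$
\sum_n(w_n^k-w_n)^2+\sum_{i\ne j}(s_{ij}^k-s_{ij})^2\to0.\tag{5.2}
$$

*Proof.* Suppose that the $w_n^k$ and the $s_{ij}^k$ converge termwise to $w_n$ and $s_{ij}$. Then (5.2) is equivalent to $S(\lambda^k,w^k)\to S(\lambda,w)$. Indeed, each statement says that the tails of the corresponding series are uniformly small, and $F(s)$ is comparable to $(s-1)^2$ whenever one of the two is small. By (1.4), condition (5.2) is then equivalent to $\|V_k\|\to\|V\|$. This proves necessity.

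Conversely, (5.2) gives $\|V_k\|\to\|V\|$. Lemma A.3, applied to $\lambda^k-\lambda$, gives $\lambda_n^k\to\lambda_n$. So every weak limit point of $(V_k)$ has the data of $V$ and equals $V$. Weak convergence and convergence of the norms imply $V_k\to V$. ∎

### 5.3 Extremal problems

Apart from the first, the eigenvalues are not concave functions of the potential. The sum rule nevertheless turns their optimisation into a convex problem.

**5.3 Corollary.** *Let $r>0$. The spectra of the operators $A_V$ with $\|V\|\le r$ form the convex set*
$$
\{\lambda:\ E(\lambda)\le r^2/4,\ \lambda_n-a_n\to0\}.
$$
*Every non-zero finite linear combination $\sum\beta_n\lambda_n(V)$ has exactly one maximiser in the ball $\|V\|\le r$. In particular, this holds for every gap $\lambda_{n+1}-\lambda_n$.*

*Proof.* The first assertion follows from Corollary 1.4 and the convexity of $F$. A maximiser exists by weak compactness.

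If its spectrum satisfied $E(\lambda)<r^2/4$, we could add a small positive multiple of $(\beta_n)$ to $\lambda$ and increase the functional. So $E(\lambda)=r^2/4$, and then $w\equiv1$ by (1.4).

The numbers $s_{ij}$ and the condition at infinity determine $\lambda$, so $E$ is strictly convex. If two maximisers had different spectra, their midpoint would be a maximising spectrum with $E<r^2/4$. This is impossible. ∎

### 5.4 An example

Let $\kappa>-1$, $\omega=\infty$ and $H(t)=\operatorname{diag}\big((1+\kappa t)^2,(1+\kappa t)^{-2}\big)$. The substitution $y_1=f/(1+\kappa t)$ reduces (1.1) to $f''=-z^2f$, and one finds $q(z)=-\cot z-\kappa/z$. So $\lambda_n=\pi n$ and $w_0=1+\kappa$, while all other $w_n$ equal $1$. On the other side, $\zeta(t)=i(1+\kappa t)^2$, and
$$
\frac14\mathcal E(H)=\int_0^1\frac{(1-t)\kappa^2}{(1+\kappa t)^2}\,dt=\kappa-\log(1+\kappa)=F(w_0),
$$
in agreement with (1.3).

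## 6. Relation to previous work

### 6.1 Szegő and Killip–Simon theorems

Sum rules with non-negative terms go back to Szegő and Verblunsky; see [22]. Killip and Simon proved such rules for Jacobi matrices [12] and for $-d^2/dx^2+V$ with $V\in L^2$ [13]. Bessonov and Denisov [2] characterised the canonical systems with a finite logarithmic integral. In all these theorems the unperturbed spectrum is absolutely continuous. In (1.3) and (1.4) the logarithmic integral is replaced by the entropy of the individual masses, and an interaction between all pairs of eigenvalues appears.

For Dirac systems, Krein's theory relates the left-hand side of (1.3) to the determinant of a truncated convolution operator; see [6]. Theorem 1.1 evaluates that side in terms of eigenvalues and norming constants.

### 6.2 Random matrices

The idea that a sum rule compares two descriptions of one matrix ensemble is due to Gamboa, Nagel and Rouault [9]; see also [4]. They let the size of the matrix tend to infinity on the macroscopic scale. Lemmas 2.1 and 2.2 are rearrangements of the densities in [11, 7], and we take limits on the scale of single eigenvalues.

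The limiting operators are deterministic versions of the stochastic Airy operator of Ramírez, Rider and Virág [18] and of the $\mathrm{Sine}_\beta$ operator of Valkó and Virág [24]. Lemma 4.1 is modelled on the convergence theorem in [18]. The description of a Hamiltonian by a hyperbolic path, and its link with the Schur algorithm, follow [24].

The quadratic part of $E$ at the Airy zeros corresponds to the Gaussian fluctuations at $\beta=\infty$ studied in [10]. The functional $E$ is related to the renormalised energy of [23], but it is a total energy rather than an energy per unit length.

### 6.3 Inverse problems with discrete spectrum

The classical characterisations describe spectral data through asymptotic expansions. See [17] for Schrödinger operators and [1] for Dirac operators on an interval. For confining potentials, Chelkak, Kargaev and Korotyaev [5] characterised the data of the harmonic oscillator under perturbations with $V',xV\in L^2$. Toloza and Uribe [25] obtained spectral asymptotics for $A_V$ with $V$ in weighted spaces.

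Theorem 1.2 requires neither smoothness nor a weight. We are not aware of an earlier characterisation for all square integrable perturbations of a confining potential, or of earlier proofs of (1.3) and (1.4).

## Appendix A. Sequences of finite energy

For a real sequence $\xi$ put
$$
D(\xi):=\sum_{i\ne j}\Big(\frac{\xi_i-\xi_j}{a_i-a_j}\Big)^2 .
$$
If $\lambda=a+\xi$, then $D(\xi)=\sum_{i\neq j}(s_{ij}-1)^2$.

**A.1 Lemma.** *Let $\lambda=a+\xi$ be strictly increasing.*

(i) *$E(\lambda)<\infty$ if and only if $D(\xi)<\infty$. In that case $\inf s_{ij}>0$. Likewise, for positive $w$, the sum $\sum F(w_n)$ is finite if and only if $w-1\in\ell^2$.*

(ii) *If $T:\mathbb R\to\mathbb R$ is non-decreasing and $1$-Lipschitz, then $a+T(\xi)$ is strictly increasing and $E(a+T(\xi))\le E(\lambda)$.*

*Proof.* Either condition in (i) forces all but finitely many $s_{ij}$ into $[\frac12,2]$. On that interval $F(s)$ is comparable to $(s-1)^2$. The same argument applies to $w$.

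In (ii), each new ratio lies between $1$ and $s_{ij}$, and $F$ is monotone on either side of $1$. ∎

**A.2 Lemma.** *Let $a_n=\pi n$, $n\in\mathbb Z$, and $E(\lambda)<\infty$. There are strictly increasing sequences $\lambda^k$, converging termwise to $\lambda$, such that $\lambda^k-a$ has finite support and $\limsup E(\lambda^k)\le E(\lambda)$.*

*Proof.* By Lemma A.1(ii) and a diagonal argument, we may assume $|\xi_n|\le M$. For $r\geq 2$ let
$$
\chi_n=\Big(1-\frac{\log(1+|n|)}{\log r}\Big)_+ .
$$
Then $\chi_n\to1$ as $r\to\infty$, and
$$
D(\chi)\le\frac C{\log^2r}\sum_{1\le m\le r}\ \sum_{l>m}\frac{\log^2(l/m)}{(l-m)^2}\le\frac C{\log^2r}\sum_{1\le m\le r}\frac1m\longrightarrow0 .
$$
The ratios belonging to $a+\chi\xi$ are $s_{ij}'+e_{ij}$, where
$$
s_{ij}'=1+\chi_i(s_{ij}-1),\qquad e_{ij}=\xi_j\,\frac{\chi_i-\chi_j}{a_i-a_j}.
$$
Here $\|e\|_{\ell^2}\le M\,D(\chi)^{1/2}\to0$.

The number $s_{ij}'$ lies between $1$ and $s_{ij}$, so it is at least $\tau:=\min\{1,\inf s_{ij}\}>0$. Once $\|e\|_{\ell^2}\le\tau/2$, all new ratios are positive. Taylor's formula and the Cauchy–Schwarz inequality then give
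$$
E(a+\chi\xi)\le E(\lambda)+\tau^{-1}D(\xi)^{1/2}\|e\|_{\ell^2}+2\tau^{-2}\|e\|_{\ell^2}^2 .\qquad∎
$$

**A.3 Lemma.** *Let $(a_n)$ be the spectrum of $A_0$, and let $D(\xi)<\infty$. Then $\xi_n$ has a finite limit $c$, and*
$$
|\xi_n-c|\le C\,D(\xi)^{1/2}\,n^{-1/3}\log(n+1).
$$

*Proof.* The Airy zeros satisfy $a_{n+1}-a_n\le Cn^{-1/3}$. Write $\xi_I$ for the mean of $\xi$ over $I$.

Let $I,I'\subset[2^m,2^{m+2})$ be intervals of integers such that $|I'|=2|I|$ and $I\cup I'$ is an interval. For $i\in I$ and $j\in I'$ we have $|a_i-a_j|\le C2^{-m/3}|I|$. Hence
$$
|\xi_I-\xi_{I'}|^2\le\frac1{|I||I'|}\sum_{i\in I,\,j\in I'}(\xi_i-\xi_j)^2\le C\,2^{-2m/3}D(\xi).
$$

Apply this first to consecutive blocks $B_m=[2^m,2^{m+1})$. The means $\xi_{B_m}$ converge to some $c$, with error at most $C2^{-m/3}D(\xi)^{1/2}$. For $n\in B_m$, apply it next to the $m$ successive halvings that lead from $B_m$ to $\{n\}$. Adding the errors proves the estimate. ∎
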